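\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\DeclareMathOperator{\las}{las}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The truncated realization problem for codes:\\ limits of the sum-of-squares hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lasserre, or sum-of-squares, hierarchy is a sequence of upper bounds on the size of a binary code. It starts with Delsarte's linear program and ends with the true value. We show that for every relative distance $\delta\in(0,1/2)$ there is $c>0$ such that, for large block length $n$, level $2^{cn}$ still exceeds the Gilbert--Varshamov bound by a factor $2^{cn}$. Hence no subexponential level can prove that the Gilbert--Varshamov rate is optimal. For sphere packings in $\RR^n$, level $2^{0.001n}$ cannot bound the density below $2^{-0.999n}$. For $\delta=1/2-\varepsilon$ and $\varepsilon\to0$, the rate of every fixed level is at least $2/3-o(1)$ times the bound of McEliece, Rodemich, Rumsey and Welch, so its order is exactly $\varepsilon^2\log(1/\varepsilon)$.
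\end{abstract}

\section*{Introduction}

Upper bounds in packing problems usually come from realization problems. One attaches a bivariate summary to a packing, lists conditions that every such summary satisfies, and shows that no function meeting these conditions could belong to a very dense packing. The strength of the method depends on how many functions meet the conditions without being realizable.

Binary codes are the standard example. Let $G(n,\delta)$ be the graph on $\{-1,1\}^n$ in which distinct words are adjacent if their Hamming distance is less than $\delta n$. Its independent sets are the codes of relative distance at least $\delta$. By the Gilbert--Varshamov (GV) bound, there are codes of rate
\[
R_{\rm GV}(\delta)=1-H(\delta),
\]
where $H$ is the binary entropy. Whether this rate is optimal is a central open problem of coding theory. The indicator $Y$ of a randomly translated code is a $\{0,1\}$-valued process with identical margins, and
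\[
\chi(x,y)=\PP(Y_x=1\mid Y_y=1)
\]
is its \emph{tail correlation function} (TCF) in the terminology of Fiebig, Strokorb and Schlather \cite{FSS}. Delsarte's linear program \cite{Del} retains only that $\chi$ is a non-negative correlation function vanishing on edges. From it, McEliece, Rodemich, Rumsey and Welch \cite{MRRW} derived the upper bound $R_{\rm MRRW}(\delta)=H(1/2-\sqrt{\delta(1-\delta)})$. As $\varepsilon\to0$,
\[
R_{\rm GV}(\tfrac12-\varepsilon)\sim \tfrac{2}{\log 2}\,\varepsilon^2,
\qquad
R_{\rm MRRW}(\tfrac12-\varepsilon)\sim 2\varepsilon^2\log_2(1/\varepsilon).
\]

Stronger conditions arise if the bivariate function has to extend to larger sets. For a finite graph $G=(V,E)$, level $t$ of the \emph{Lasserre hierarchy} is
\[
\las_t(G)=\max\sum_{x\in V}y(\{x\}),
\]
where $y$ runs over the non-negative functions on $\{S\subset V:|S|\le 2t\}$ with
\begin{equation}\label{eq:las}
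y(\emptyset)=1,\qquad y(S)=0\ \text{ if $S$ contains an edge},\qquad
\big(y(I\cup J)\big)_{|I|,|J|\le t}\succeq0 .
\end{equation}
For a random independent set $C$, the function $y(S)=\PP(S\subset C)$ qualifies. The numbers $\las_t(G)$ decrease to the independence number of $G$. Laurent \cite{Lau} proposed this hierarchy for codes. Its first level is Delsarte's bound \cite{Sch79}, and the three- and four-point bounds of \cite{Sch05,GMS} are implied by fixed levels.

The first level is well understood. Samorodnitsky \cite{Sam} and Navon and Samorodnitsky \cite{NS} showed that its rate exceeds $R_{\rm GV}$ and has order $\varepsilon^2\log(1/\varepsilon)$ at $\delta=1/2-\varepsilon$. Salmon \cite{Sal} has now determined this rate exactly. The higher levels have therefore been natural candidates for closing the gap, but they have resisted asymptotic analysis, as Coregliano, Jeronimo and Jones stress in \cite{CJJ}. We know of no published lower bound on the rate of any level $t\ge2$ that is better than $R_{\rm GV}$. This leaves the following questions.

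{\it
\begin{enumerate}[(A)]
\item Can a fixed level of the hierarchy, or even a level $2^{o(n)}$, prove that the GV rate is optimal for some $\delta\in(0,1/2)$?
\item Can a fixed level improve the order $\varepsilon^2\log(1/\varepsilon)$ of the MRRW bound?
\end{enumerate}
}

For sphere packings in $\RR^n$, the counterpart of the GV bound is Minkowski's density $2^{-n}$. The linear program of Cohn and Elkies \cite{CE} lies exponentially above it \cite{TS}. Higher bounds were developed in \cite{dLV,CS,CdLS}, and Cohn and Salmon \cite{CS} proved that the hierarchy converges to the optimal density.

{\it
\begin{enumerate}
\item[(C)] Can a level $2^{o(n)}$ prove that Minkowski's exponent is optimal?
\end{enumerate}
}

The answer to all three questions is no. Our constructions have a parallel in the view taken in \cite{FSS}: the TCFs are the bivariate projections of the normalized completely alternating set functions, so realizing a bivariate function means completing it to a set function. Such a completion is far from unique. We choose completions that satisfy \eqref{eq:las} and have a large value.

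\textbf{Part I} answers (A) and (C). We complete the TCF of independent events in an unusual way and glue the resulting finite models along a sparse subgraph. This gives a lower bound for every graph with few common neighbours (Theorem~\ref{thm:general}), and from it the results for codes and packings (Theorem~\ref{thm:main}).

\textbf{Part II} answers (B). There we complete a suitable kernel on the cube by taking products (Theorem~\ref{thm:log}). The two parts can be read independently.

\bigskip
{\noindent\textbf{\large Part I\\[2mm] Exponential levels at every distance}}
\medskip

\noindent Section~\ref{s:model} gives the finite model and Section~\ref{s:glue} the gluing procedure. Section~\ref{s:sparse} finds a subgraph on which the procedure works, and Section~\ref{s:apps} contains the applications.

\section{A finite model with the TCF of independent events}\label{s:model}

\begin{lemma}\label{lem:model}
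Let $a\ge1$ be an integer, $k=a(a+1)$ and $\rho=1/(a+1)$. There are pairwise independent Bernoulli$(\rho)$ variables $Y_0,\dots,Y_k$ with
\[
\PP(Y_0=1,\ Y_1=\dots=Y_k=0)=\rho/2 .
\]
\end{lemma}

\begin{proof}
Let $(Y_0,Z)$ take the values $(0,a)$, $(1,0)$ and $(1,2a)$ with probabilities $1-\rho$, $\rho/2$ and $\rho/2$. Given this pair, let $(Y_1,\dots,Y_k)$ be the indicator of a uniformly chosen set of size $Z$. For $i\ge1$ we have $\EE(Y_i\mid Y_0)=a/k=\rho$. Moreover,
\[
\EE Z(Z-1)=a^2+\rho a^2-a=a^2-\frac{a}{a+1}=k(k-1)\rho^2 ,
\]
so $\EE Y_iY_j=\rho^2$ for $1\le i<j\le k$.
\end{proof}

\begin{remark}
Fully independent variables have the same TCF, but they give this event probability $\rho(1-\rho)^k\le\rho e^{-a}$. The whole gain in Part I comes from the difference between these two completions.
\end{remark}

\section{Gluing pairwise independent models}\label{s:glue}

Let $W$ be a finite set, and let $(\eta_x)_{x\in W}$ be independent Bernoulli$(\rho)$ variables under $\PP$, where $0<\rho<1$. For every $x\in W$ we are given a \emph{block} $B_x\subset W$ containing $x$. We are also given a probability density $f_x$ with respect to $\PP$ that depends only on the variables in $B_x$ and under which they are pairwise independent Bernoulli$(\rho)$. Thus, integrating out all but at most two of its variables turns $f_x$ into $1$. For $U\subset W$ put
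\[
B(U)=\bigcup_{x\in U}B_x,\qquad f_U=\prod_{x\in U}f_x,\qquad
\omega(U)=\sum_{x\in U}|B_x|-|B(U)| .
\]

The next result is a version of the sum-of-squares lower bound for pairwise independent constraints, due to Barak, Chan and Kothari \cite{BCK} and Kothari, Mori, O'Donnell and Witmer \cite{KMOW}. The use of closed sets comes from these papers and from \cite{BGMT}. We need biased variables and large blocks, so we give a full proof. It replaces their local Gram--Schmidt procedure by a deformation argument.

\begin{proposition}[Gluing]\label{prop:glue}
Let $\tau\ge1$ and $\Lambda=2000(k+1)\tau$. Suppose that every element of $W$ lies in at most $k+1$ blocks and that
\begin{equation}\label{eq:overlap}
\omega(U)\le\tfrac75(|U|-1)\qquad\text{whenever } 1\le|U|\le\Lambda .
\end{equation}
Then there is a linear functional $\pE$ on the polynomials in $\eta$ of degree at most $2\tau$ with the following properties.
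\begin{enumerate}[a)]
\item On the functions of any given set of at most $2\tau$ variables, $\pE$ is the expectation under a probability measure. If this set is $B_x$, the measure has density $f_x$.
\item $\pE F^2\ge0$ whenever $\deg F\le\tau$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{1st step: Closed sets.}
Let $\varphi(U)=\frac{29}{20}|U|-\omega(U)$. Call $A$ \emph{closed} if $|A|\le\Lambda/2$ and $\varphi(A')\ge\varphi(A)$ for all $A'\supset A$ with $|A'|\le\Lambda$. By \eqref{eq:overlap},
\[
(|U|+28)/20\le\varphi(U)\le29|U|/20\qquad\text{for } 1\le|U|\le\Lambda .
\]
Hence the empty set and all singletons are closed. Minimizing $\varphi$ over supersets of size at most $\Lambda$ shows that every $U$ with $29|U|\le\Lambda/2$ lies in a closed set of size at most $29|U|$.

\smallskip
\emph{2nd step: Conditioning does not raise the degree.}
Let $A$ be closed, let $A'\supset A$ with $|A'|\le\Lambda$, and let $F$ depend only on the variables in $T$. We claim that
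\begin{equation}\label{eq:cond}
\EE\big(Ff_{A'\setminus A}\mid \eta_y,\ y\in B(A)\big)
\end{equation}
depends on at most $|T|$ variables, and that it equals $F$ if $T\subset B(A)$.

Start with $K=A'\setminus A$. If for some $x\in K$ the block $B_x$ meets $T\cup B((A\cup K)\setminus\{x\})$ in at most two elements, integrate out its other variables. This removes $x$ from $K$ without changing \eqref{eq:cond}. Repeat as long as possible.

For the final $K$, let $m(y)$ count the $x\in K$ with $y\in B_x$. Each remaining block contains at least three elements $y$ of the following kinds:
\[
y\in B(A);\qquad y\notin B(A),\ m(y)\ge2;\qquad y\in T\setminus B(A),\ m(y)=1 .
\]
Let $B(K)$ contain $b$ elements of the first kind and $z$ of the third. The contributions of the three kinds to $\omega(A\cup K)-\omega(A)$ are $m(y)$, $m(y)-1$ and $0$. These are at least $(m(y)+1)/2$, $m(y)/2$ and $(m(y)-1)/2$, respectively. As $A$ is closed,
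\[
\tfrac12(3|K|+b-z)\le\omega(A\cup K)-\omega(A)\le\tfrac{29}{20}|K| .
\]
Thus $b+|K|/10\le z\le|T\setminus B(A)|$. The function \eqref{eq:cond} depends on at most $|T\cap B(A)|+b\le|T|$ variables. If $T\subset B(A)$, then $K=\emptyset$ and \eqref{eq:cond} equals $F$.

\smallskip
\emph{3rd step: The functional.}
For a function $F$ of the variables in $T$, where $|T|\le2\tau$, set $\pE F=\EE(Ff_A)$ with $A$ closed and $T\subset B(A)$. Such an $A$ exists because $x\in B_x$. By the second step, two choices of $A$ give the same value as their union. The choice $A=\emptyset$ gives $\pE1=1$. These values are consistent with the expansion of $F$ into multilinear monomials, so $\pE$ extends linearly. Since singletons are closed, a) follows.

\smallskip
\emph{4th step: Positivity.}
Replace every $f_x$ by $1-s+sf_x$, where $0\le s\le1$. This preserves the hypotheses and the closed sets. Let
\[
e_T=\prod_{x\in T}\frac{\eta_x-\rho}{\sqrt{\rho(1-\rho)}},
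\qquad
M_s=\big(\pE(e_Te_{T'})\big)_{|T|,|T'|\le\tau}.
\]
The symmetric matrix $M_s$ is continuous in $s$, and $M_0$ is the identity. To prove $M_1\succeq0$, it therefore suffices to show that $M_s$ is invertible for $s<1$. Fix such an $s$, so that all densities are strictly positive.

Given $|T|\le\tau$, let $U=\{x:B_x\cap T\neq\emptyset\}$ and choose a closed set $A\supset U$ with $|A|\le29(k+1)\tau$. Let $F_T$ be the orthogonal projection of $e_T/f_U$, in $L^2(f_A\,d\PP)$, onto the polynomials of degree at most $\tau$ in the variables of $B(A)$.

For $|T'|\le\tau$ choose a closed set $A'\supset A\cup T'$, which is possible because $870(k+1)\tau\le\Lambda/2$. By the second step, the function \eqref{eq:cond} with $F=e_{T'}$ lies in the space onto which we projected. Hence
\[
\pE(F_Te_{T'})=\EE(F_Te_{T'}f_{A'})=\EE\big((e_T/f_U)\,e_{T'}f_{A'}\big)
=\EE(e_Te_{T'}f_{A'\setminus U}).
\]
The function $f_{A'\setminus U}$ does not involve the variables in $T$, and it has mean $1$ by the second step applied to the empty closed set. So the last expression vanishes unless $T\subset T'$, and it equals $1$ for $T=T'$. Thus the coefficient matrix of the polynomials $F_T$, multiplied by $M_s$, is triangular with unit diagonal. In particular, $M_s$ is invertible.
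\end{proof}

\section{Graphs with few common neighbours}\label{s:sparse}

Let $G=(V,E)$ have maximum degree at most $\Delta$, and let $\beta\ge1/\Delta$. Two distinct vertices are \emph{twins} if they have more than $\beta\Delta$ common neighbours. We call $G$ \emph{$(\Delta,\beta)$-spread} if every vertex has at most $\beta\Delta$ twins. In this section $\beta$ is smaller than a suitable absolute constant, and
\[
a=\lfloor\beta^{-1/125}\rfloor,\qquad k=a(a+1),\qquad L=2000(k+1)^3a .
\]
We write $e(U)$ for the number of edges inside $U$. The idea of sampling vertices and then discarding those of large degree or codegree is also used in \cite{CJMS}.

\begin{lemma}[A locally sparse subgraph]\label{lem:sparse}
If $G$ is $(\Delta,\beta)$-spread, there is a set $W\subset V$ with $|W|\ge a^2|V|/(16\Delta)$ that induces a graph of maximum degree at most $k$ and satisfies
\begin{equation}\label{eq:sparse}
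e(U)\le\tfrac76(|U|-1)\qquad\text{for all } U\subset W \text{ with } 1\le|U|\le L .
\end{equation}
\end{lemma}

\begin{proof}
Let $D=a^2/8$. Then $L^{14}D^{13}\beta=O(a^{124}\beta)$ is as small as we wish. Sample each vertex independently with probability $D/\Delta\le1$. Call a sequence of distinct sampled vertices $x_1,\dots,x_v$ with $2\le v\le L$ \emph{bad} if
\begin{itemize}
\item it contains no pair of twins,
\item each of $x_2,\dots,x_v$ has an earlier neighbour, and
\item more than $(v-1)/13$ of them have at least two earlier neighbours.
\end{itemize}

Condition on a given vertex $x$ being sampled. When a bad sequence is built term by term, there are at most $L\Delta$ choices for the next vertex, and at most $L^2\beta\Delta$ if it is to have two earlier neighbours. The expected number of bad sequences starting at $x$ is therefore at most
\[
\sum_{v\ge2}\big(2LD(L\beta)^{1/13}\big)^{v-1}\le\tfrac18 .
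\]
The probability that $x$ has a sampled twin is at most $\beta D\le1/8$. The probability that it has more than $k$ sampled neighbours is at most $D/k\le1/8$. Let $W$ consist of the sampled vertices with none of these three defects. Then $\EE|W|\ge D|V|/(2\Delta)$, and we fix an outcome of at least this size.

We prove \eqref{eq:sparse} by induction on $v=|U|$, and may assume that $U$ is connected. List $U$ so that every vertex but the first has an earlier neighbour, always choosing a vertex with at least two earlier neighbours if there is one. Let $J$ be the set of vertices with at least two earlier neighbours. The list is not bad, so $|J|\le(v-1)/13$.

Once the second neighbour of $x\in J$ has been listed, only members of $J$ are listed until $x$ is. Hence all earlier neighbours of $x$ beyond the first two belong to $J$. By induction,
\[
e(U)\le v-1+|J|+e(J)\le v-1+\tfrac{13}{6}|J|\le\tfrac76(v-1). \qedhere
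\]
\end{proof}

\begin{theorem}\label{thm:general}
If $G$ is $(\Delta,\beta)$-spread and $\beta$ is sufficiently small, then
\[
\las_a(G)\ge\frac{a}{64}\cdot\frac{|V|}{\Delta},\qquad\text{where } a=\lfloor\beta^{-1/125}\rfloor .
\]
\end{theorem}

\begin{proof}
Take $W$ from Lemma~\ref{lem:sparse} and order it arbitrarily. Let $B_x$ consist of $x$ and its earlier neighbours in $W$. Blocks have at most $k+1$ elements, and every element lies in at most $k+1$ blocks. Let $f_x$ be the density of $(Y_0,\dots,Y_{|B_x|-1})$ from Lemma~\ref{lem:model}, with $Y_0$ placed at $x$. Put $\tau=(k+1)a$, so that $L=(k+1)\Lambda$.

To check \eqref{eq:overlap}, let $1\le|U|\le\Lambda$. Let $U'$ be the set of vertices outside $U$ that lie in at least two of the blocks $B_x$, $x\in U$. Then $|U'|\le\omega(U)$ and $|U\cup U'|\le L$. The pairs $(x,y)$ with $x\in U$ and $y\in(B_x\setminus\{x\})\cap(U\cup U')$ give $\omega(U)+|U'|$ distinct edges. So \eqref{eq:sparse} yields
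\[
\omega(U)\le\tfrac76(|U|-1)+\tfrac16|U'|\le\tfrac76(|U|-1)+\tfrac16\omega(U),
\]
which is \eqref{eq:overlap}. With $\pE$ from Proposition~\ref{prop:glue}, define
\[
\xi_x=\eta_x\prod_{z\in B_x\setminus\{x\}}(1-\eta_z),\qquad
y(S)=\pE\prod_{x\in S}\xi_x\quad(S\subset W,\ |S|\le2a),
\]
and put $y(S)=0$ if $S\not\subset W$. The functions $\xi_x$ are $\{0,1\}$-valued, and $\xi_x\xi_z=0$ for every edge $\{x,z\}$. A product of $a$ of them has degree at most $\tau$. Hence $y$ is non-negative and satisfies \eqref{eq:las} with $t=a$. Finally, $y(\{x\})\ge\rho/2\ge1/(4a)$ for every $x\in W$.
\end{proof}

\begin{remark}
For actual independent sets, sparse neighbourhoods give a gain of order $\log(1/\beta)$ over $|V|/\Delta$. This is how Jiang and Vardy \cite{JV} improved the GV bound by a factor of order $n$. In Theorem~\ref{thm:general} the gain is a power of $1/\beta$. Gains of a power of the degree were obtained in \cite{JPRTX,KPX} for Erd\H{o}s--R\'enyi graphs, by methods that use the independence of the edges.
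\end{remark}

\section{Binary codes and sphere packings}\label{s:apps}

For a finite set $V\subset\RR^n$, let $G_V$ join distinct points at distance less than $1$. Let $v_n$ be the volume of the unit ball, and put
\[
\mathcal D_t(n)=\liminf_{\ell\to\infty}\ \frac{2^{-n}v_n}{\ell^n}\ \sup\big\{\las_t(G_V): V\subset[0,\ell]^n\text{ finite}\big\}.
\]
The programs of \cite{dLV,CS} admit all finitely supported solutions, so their density bounds at level $t$ are at least $\mathcal D_t(n)$. We can now answer Questions (A) and (C).

\begin{theorem}\label{thm:main}
\begin{enumerate}[a)]
\item For every $\delta\in(0,1/2)$ there is $c>0$ such that, for all large $n$,
\[
\las_t(G(n,\delta))\ge2^{(R_{\rm GV}(\delta)+c)n}\qquad\text{for all } t\le2^{cn}.
\]
\item For all large $n$ we have $\mathcal D_t(n)\ge2^{-0.999n}$ for all $t\le2^{0.001n}$.
\end{enumerate}
\end{theorem}

\begin{proof}
a) The graph is regular of degree $\Delta=2^{(H(\delta)+o(1))n}$. Only $2^{(H(\delta/2)+o(1))n}$ words lie within distance $\delta n/2$ of a given word $x$. Let $y$ be at distance $w\ge\delta n/2$ from $x$, and fix $\gamma>0$ with $(1-2\delta-2\gamma)\delta/2\ge\gamma$.

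Choose a neighbour $z$ of $x$ uniformly. Except with exponentially small probability, $z$ differs from $x$ in at least $(\delta-\gamma)n$ positions. By Hoeffding's inequality for sampling without replacement, except with exponentially small probability, at most $(\delta+\gamma)w$ of these are positions where $x$ and $y$ differ. In that case the distance from $z$ to $y$ is at least
\[
(\delta-\gamma)n+(1-2\delta-2\gamma)w\ge\delta n .
\]
Thus $G(n,\delta)$ is $(\Delta,2^{-c'n})$-spread for some $c'=c'(\delta)>0$ and all large $n$. Theorem~\ref{thm:general} gives the assertion for any $c<c'/125$.

b) Let $r=2/\sqrt5$. Two unit balls whose centres are at least $r$ apart intersect inside a ball of radius $\sqrt{1-r^2/4}=r$. Let $V$ be the cubic grid of mesh $\mu$ in $[0,\ell]^n$, so that $|V|\ge(\ell/\mu)^n$. For small $\mu$, the graph $G_V$ is $(\Delta,r^n)$-spread with $\Delta=2v_n\mu^{-n}$. Theorem~\ref{thm:general} gives
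\[
\mathcal D_a(n)\ge\frac{a}{128}\,2^{-n},\qquad a=\lfloor(5/4)^{n/250}\rfloor .
\]
It remains to note that $\log_2(5/4)/250>0.0012$.
\end{proof}

\bigskip
{\noindent\textbf{\large Part II\\[2mm] Fixed levels at distance close to $1/2$}}
\medskip

\noindent The gain in Part I is too small to decide Question (B). We now fix the level $t$ and study
\[
R_t(\delta)=\liminf_{n\to\infty}\frac1n\log_2\las_t(G(n,\delta)).
\]
Section~\ref{s:product} gives a criterion for completing a kernel by products. Section~\ref{s:narrow} constructs a distribution on the cube from which Section~\ref{s:log} derives a kernel meeting the criterion. Section~\ref{s:open} lists what remains open.

\section{Completing a bivariate function by products}\label{s:product}

Let $G=(V,E)$ be a finite graph and $M\ge1$. Let $g:V\times V\to[0,M]$ be symmetric and vanish on the diagonal and on all edges. For a set or tuple $S$, write $g(S)$ for the product of $g$ over its unordered pairs of entries. We consider the completion
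\begin{equation}\label{eq:product}
y(S)=(m/|V|)^{|S|}\,g(S).
\end{equation}
This product form is known from the realization problem for point processes \cite{KLS}, and closely related forms are used for the clique problem \cite{FK,MPW}.

Let $\mathcal G_{a,b}$ be the set of bipartite graphs $\Gamma\subset\{1,\dots,a\}\times\{1,\dots,b\}$ without isolated vertices. Put $h=g-1$ and
\[
K_\Gamma(x_1,\dots,x_a;z_1,\dots,z_b)=\prod_{(i,j)\in\Gamma}h(x_i,z_j).
\]
We regard $K_\Gamma$ as an operator from $L^2(V^b)$ to $L^2(V^a)$, with uniform probability measures on both sides.

\begin{proposition}\label{prop:product}
Let $c_t=(t^2\,2^{t^2}t!)^{-1}$. If
\[
m^{(a+b)/2}\,\|K_\Gamma\|\le c_tM^{-t^2}\qquad\text{for all } 1\le a,b\le t \text{ and } \Gamma\in\mathcal G_{a,b},
\]
then $\las_t(G)\ge m$.
\end{proposition}

\begin{proof}
Only the positive semi-definiteness of \eqref{eq:product} needs proof. For functions on finite tuples, write $\int dA=\sum_{a\ge0}\frac{m^a}{a!}\EE_{A\in V^a}$, and let $CA$ denote concatenation. Given a function $F$ on sets of size at most $t$, put $\phi(A)=F(A)g(A)$. This is read as zero if $A$ has a repeated entry or length greater than $t$. Separating $C=I\cap J$ gives
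\[
Q:=\sum_{I,J}F(I)F(J)\,y(I\cup J)
=\int\frac{dC}{g(C)}\iint\phi(CA)\,\phi(CB)\prod_{x\in A,\,z\in B}\big(1+h(x,z)\big)\,dA\,dB .
\]
Here and below $C$ is restricted to $g(C)>0$. Tuples $A$ and $B$ with a common entry contribute nothing, because $g$ vanishes on the diagonal.

Expand the product as a sum over bipartite graphs, and integrate out the isolated entries of $A$ and $B$. With $\psi(C)=\int\phi(CA)\,dA$, the result is
\[
Q=\int\frac{dC}{g(C)}\Big(\psi(C)^2+\sum_{a,b=1}^t\frac{m^{a+b}}{a!\,b!}\sum_{\Gamma\in\mathcal G_{a,b}}\big\langle\psi(C\,\cdot),K_\Gamma\,\psi(C\,\cdot)\big\rangle\Big).
\]
Let $Q_0=\int\psi(C)^2g(C)^{-1}dC$ be the first term. Note that $\psi(CA)=0$ unless $CA$ has length at most $t$ and $g(CA)>0$. In that case $g(CA)\le M^{t^2}g(C)$. Therefore
\[
\int\frac{dC}{g(C)}\,m^a\,\EE_{A\in V^a}\psi(CA)^2\le t!\,M^{t^2}Q_0 .
\]
By Cauchy--Schwarz, each of the at most $t^22^{t^2}$ graphs $\Gamma$ contributes at most $c_t\,t!\,Q_0$ in absolute value. Hence $Q\ge0$.
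\end{proof}

\section{Narrow distributions with binomial moments}\label{s:narrow}

From now on $V=\{-1,1\}^n$. We write $xy$ for the coordinatewise product and $S(x)$ for the sum of the coordinates. A function $f$ of $S(x)$ has an expansion $f=\sum_{\ell=0}^n\widehat f(\ell)\,p_\ell$, where $p_\ell$ is the $\ell$-th elementary symmetric polynomial. On $V$, the function $p_\ell$ is a polynomial of degree $\ell$ in $S$.

Distributions as in the next lemma, with $s=O(\sqrt{jn})$, appear in \cite{BHLV}. Here the leading constant matters.

\begin{lemma}\label{lem:narrow}
Let $j\ge1$, $s\equiv n\pmod 2$ and $2\sqrt{jn}+4j+1\le s<n$. There is a probability density $g_0$ on $V$ that depends only on $S$, is supported on $\{|S|\le s\}$ and satisfies $\widehat{g_0}(\ell)=0$ for $1\le\ell<2j$.
\end{lemma}

\begin{proof}
Let $Z$ be standard normal, and let $X_1,X_2,X_3$ be chi-squared with $n-s$, $s+1$ and $s+2$ degrees of freedom, all independent. Put $\Sigma=(X_1/(X_2X_3))^{1/2}$ and $\Theta=\Sigma Z$. For $2i\le s$,
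\[
\EE\Sigma^{2i}=\frac{(n-s)(n-s+2)\cdots(n-s+2i-2)}{s(s-1)\cdots(s-2i+1)} .
\]
Consequently, for $\ell\le s$, the number $\binom{s}{\ell}\EE\Theta^\ell$ is the coefficient of $w^\ell$ in $(1-w^2)^{-(n-s)/2}$. Also,
\[
b^2:=4j\,\frac{\EE\Sigma^{4j+2}}{\EE\Sigma^{4j}}=\frac{4j(n-s+4j)}{(s-4j)(s-4j-1)}\le1 .
\]

Let $f$ be a real polynomial of degree less than $j$, and put $q(\sigma)=\EE f(\sigma Z)^2$. The Hermite recurrence gives $\EE Z^2f(\sigma Z)^2\le4j\,q(\sigma)$. By Gaussian integration by parts,
\[
\sigma q'(\sigma)=\EE(Z^2-1)f(\sigma Z)^2\le4j\,q(\sigma).
\]
So $q(\sigma)/\sigma^{4j}$ is non-increasing. If $\kappa$ is its value at $\sigma=b/(2\sqrt j)$, then
\[
\EE(b^2-\Theta^2)f(\Theta)^2\ge\EE(b^2-4j\Sigma^2)\,q(\Sigma)\ge\kappa\,\EE(b^2-4j\Sigma^2)\Sigma^{4j}=0 .
\]
By Cauchy--Schwarz, $|\EE\,\Theta f(\Theta)^2|\le\EE f(\Theta)^2$.

Let $\Theta'$ be distributed according to the $j$-point Gauss quadrature of $\Theta$, so that the two have the same moments of order less than $2j$. Taking for $f$ the Lagrange polynomials of the nodes shows that $|\Theta'|\le1$. Given $\Theta'$, let $S'$ be a sum of $s$ independent signs of mean $\Theta'$. Then
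\[
\EE e^{uS'}=(\cosh u)^s\,\EE(1+\Theta'\tanh u)^s=(\cosh u)^n+O(u^{2j}).
\]
Thus $S'$ has the same moments of order less than $2j$ as $S$ has under the uniform distribution. Let $g_0$ be the density of a uniformly chosen word with sum $S'$.
\end{proof}

\section{The logarithmic factor persists}\label{s:log}

Let $\varepsilon>0$ be small, and put
\[
\zeta=1/\log(1/\varepsilon),\qquad N=\varepsilon^{-2\varepsilon^2n}=\exp(2\varepsilon^2n/\zeta).
\]
In this section $t$ is fixed, and $o(1)$ refers to letting first $n\to\infty$ and then $\varepsilon\to0$. A quantity is \emph{negligible} if, for every fixed $C$, it is eventually at most $N^{-C}$ in this limit. For example, $\zeta^{-O(\varepsilon^2n)}=N^{o(1)}$, while $\exp(-c\varepsilon^2n/\zeta^2)$ is negligible for each $c>0$.

\begin{lemma}[The kernel]\label{lem:kernel}
There is a function $g:V\to[0,N^{o(1)}]$ that depends only on $S$, vanishes for $|S|>2\varepsilon n$, and for which $h=g-1$ has the following properties.
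\begin{enumerate}[a)]
\item $|\widehat h(\ell)|\le N^{-1+o(1)}$ for all $\ell$.
\item If $r\le2t$ and $x_1,\dots,x_r\in V$ satisfy $|S(x_ix_{i'})|\le\varepsilon n/\zeta$ for all $i\ne i'$, then
\[
\Big|\EE_y\prod_{i=1}^r h(x_iy)\Big|\le N^{-r/2+o(1)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:narrow} with $j=\lfloor(1-3\zeta)\varepsilon^2n\rfloor$ and the largest $s\le2(1-\zeta)\varepsilon n$ of the right parity. Then $\varepsilon^{2j}=N^{-1+o(1)}$ and
\[
g_0\le2^n\Big/\binom{n}{(n+s)/2}=N^{o(1)} .
\]
Flip each coordinate of a sample from $g_0$ independently with probability $\nu=\zeta^4$, and let $g_1$ be the resulting density. It obeys the same upper bound, and $\widehat{g_1}(\ell)=0$ for $1\le\ell<2j$. By Bernstein's inequality, its mass on $\{|S|>2\varepsilon n\}$ is at most $2\exp(-\varepsilon^2n/(4\zeta^2))$, which is negligible. Let $g$ equal $g_1$ on $\{|S|\le2\varepsilon n\}$ and $0$ elsewhere.

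We approximate $h$ by a function with rapidly decaying coefficients. The values of $S$ differ by even integers, so Fourier inversion gives
\[
g_0(x)=\int_{-\pi/2}^{\pi/2}w(\theta)\,e^{\mathrm i\theta S(x)}\,d\theta\qquad\text{with } |w|\le N^{o(1)} .
\]
Writing $x(p)$ for the coordinates of $x$, we obtain
\[
g_1(x)=\int_{-\pi/2}^{\pi/2}w(\theta)\prod_{p=1}^n\big(\cos\theta+\mathrm i(1-2\nu)\,x(p)\sin\theta\big)\,d\theta .
\]
The product has modulus at most $\exp(-\nu n\sin^2\theta)$. Hence the range $|\sin\theta|>\varepsilon/\zeta^3$ makes a uniformly negligible contribution. Let $h_0+1$ be the integral over the remaining range. Then $|h_0|\le N^{o(1)}$, the mean of $|h-h_0|$ is negligible, and
\begin{equation}\label{eq:coeff}
\widehat{h_0}(\ell)\ \text{ is negligible for }\ell<2j,\qquad
|\widehat{h_0}(\ell)|\le N^{o(1)}(\varepsilon/\zeta^3)^\ell\ \text{ for }\ell\ge2j .
\end{equation}
This proves a).

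In b) we may replace $h$ by $h_0$, one factor at a time, with negligible error. The mean $\EE_y\prod_i p_{\ell_i}(x_iy)$ is the coefficient of $z_1^{\ell_1}\cdots z_r^{\ell_r}$ in
\[
\Phi(z)=\EE_y\prod_{p=1}^n\prod_{i=1}^r\big(1+z_i\,x_i(p)\,y(p)\big).
\]
If all $|z_i|$ equal $R:=\sqrt{\zeta\varepsilon}$, then
\[
|\Phi(z)|=\prod_{p=1}^n\Big|1+\sum_{i<i'}z_iz_{i'}\,x_i(p)\,x_{i'}(p)+O_t(R^4)\Big|
\le\exp\big(O_t(R^2\varepsilon n/\zeta+R^4n)\big)=N^{o(1)} .
\]
Cauchy's estimate now gives
\[
\Big|\EE_y\prod_{i=1}^rh_0(x_iy)\Big|\le N^{o(1)}\Big(\sum_\ell|\widehat{h_0}(\ell)|\,R^{-\ell}\Big)^r .
\]
By \eqref{eq:coeff}, the terms with $\ell<2j$ have a negligible sum. The others sum to at most $N^{o(1)}(\varepsilon^{1/2}\zeta^{-7/2})^{2j}=N^{-1/2+o(1)}$.
\end{proof}

\begin{theorem}\label{thm:log}
For every fixed $t\ge1$, as $\varepsilon\to0$,
\[
\big(\tfrac23-o(1)\big)\,R_{\rm MRRW}(\tfrac12-\varepsilon)\le R_t(\tfrac12-\varepsilon)\le R_{\rm MRRW}(\tfrac12-\varepsilon).
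\]
\end{theorem}

\begin{proof}
The upper bound holds for Delsarte's program \cite{MRRW}, and hence for every level. For the lower bound we use the kernel $g(xy)$ from Lemma~\ref{lem:kernel}. It vanishes on the diagonal and on the edges of $G(n,1/2-\varepsilon)$. We claim that
\begin{equation}\label{eq:norm}
\|K_\Gamma\|\le N^{-(a+b)/3+o(1)}\qquad\text{for }\Gamma\in\mathcal G_{a,b},\ a,b\le t .
\end{equation}
The operator $K_\Gamma$ is the tensor product of the operators of the components of $\Gamma$. So we may assume that $\Gamma$ is connected. For a single edge, the eigenvalues are the numbers $\widehat h(\ell)$, and Lemma~\ref{lem:kernel}\,a) applies.

Otherwise $\Gamma$ has $e\ge2$ edges, and $a+b\le e+1\le3e/2$. The kernel of $K_\Gamma K_\Gamma^*$ at $(x,x')\in V^a\times V^a$ is
\[
\prod_{v=1}^b\ \EE_y\prod_{i:(i,v)\in\Gamma}h(x_iy)\,h(x'_iy).
\]
It is always at most $N^{o(1)}$ in absolute value. By Hoeffding's inequality, all pairs among the $2a$ words $x_i,x_i'$ satisfy the hypothesis of Lemma~\ref{lem:kernel}\,b), except on a set of negligible measure. Outside that set the kernel is at most $N^{-e+o(1)}$ in absolute value. Thus
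\[
\|K_\Gamma\|^2\le\|K_\Gamma K_\Gamma^*\|_{\rm HS}\le N^{-e+o(1)},
\]
which proves \eqref{eq:norm}.

Fix $\gamma>0$ and take $m=N^{2/3-\gamma}$. Then $m^{(a+b)/2}\|K_\Gamma\|\le N^{-\gamma+o(1)}$, whereas $M=N^{o(1)}$. Proposition~\ref{prop:product} therefore applies when $\varepsilon$ is small and $n$ is large. It gives
\[
R_t(\tfrac12-\varepsilon)\ge(\tfrac23-\gamma)\,2\varepsilon^2\log_2(1/\varepsilon). \qedhere
\]
\end{proof}

\begin{remark}
The kernel also vanishes at distances above $(1/2+\varepsilon)n$. So the same lower bound holds for the hierarchy of balanced codes, in which all distances must lie in $[(1/2-\varepsilon)n,(1/2+\varepsilon)n]$.
\end{remark}

\section{Some open questions on the rates $R_t$}\label{s:open}

We have not determined $R_t(\delta)$ for any $t\ge2$. The constant $2/3$ in Theorem~\ref{thm:log} comes from the path with two edges in \eqref{eq:norm}.

{\it
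\begin{enumerate}
\item[(D)] Can $2/3$ be replaced by $1$?
\end{enumerate}
}

In Theorem~\ref{thm:log}, how small $\varepsilon$ must be depends on $t$. Theorem~\ref{thm:main} has no such restriction, but its gain is much smaller.

{\it
\begin{enumerate}
\item[(E)] Does $\inf_t R_t(1/2-\varepsilon)$ also have order $\varepsilon^2\log(1/\varepsilon)$?
\end{enumerate}
}

\section*{Discussion}

Theorem~\ref{thm:main} settles Questions (A) and (C). For each $\delta$, either there are binary codes of rate above $R_{\rm GV}(\delta)$, or the hierarchy overestimates the optimal size by an exponential factor up to an exponential level. The same alternative holds for sphere packings and Minkowski's exponent. Our constructions do not decide which case occurs, since the set functions they produce need not come from actual codes. The numerical constants have not been optimized.

Theorem~\ref{thm:log} settles Question (B). Near $\delta=1/2$, passing from Delsarte's program to any fixed level improves the MRRW rate by a factor of at most $3/2+o(1)$.

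Both results concern unrestricted codes. They leave room for hierarchies that use linearity, such as the one in \cite{CJJ}. In the language of \cite{FSS}, they show that a proof of the optimality of the GV rate would need an inequality for the polytope of TCFs that does not follow from the conditions \eqref{eq:las} at any subexponential level.

\end{document}
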